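\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Sine}{\mathrm{Sine}_\beta}

\begin{document}
\title{The Bessel and sine point processes for random matrices without independence or invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}
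\maketitle

\begin{abstract}
We show that the Bessel point process governs the hard edge of a random matrix under essentially one analytic assumption: the Hessian of the logarithm of the density is bounded from below at the Gaussian order. The entries may be strongly dependent, and the law need not be invariant, log-concave or close to a solvable one. On the scale $1/n$, the singular values either escape to infinity or form a dilated Bessel process. Under the same assumption, a real symmetric or complex Hermitian matrix has sine process statistics in the bulk, after averaging over the energy. As applications, we obtain universality for multi-matrix models outside the perturbative regime and for Wilson loops at any coupling. We also obtain universality of the coupled Painlev\'e V formula for the generating function of the smallest singular values.
\end{abstract}

\section{Introduction}

The Bessel point process describes the smallest singular values of a large, almost square, Gaussian matrix. Let $\F=\R$ and $\beta=1$, or $\F=\mathbb C$ and $\beta=2$, and fix an integer $\alpha\ge0$. Let $\sigma_1\le\dots\le\sigma_n$ be the singular values of an $n\times(n+\alpha)$ matrix of independent centred Gaussians in $\F$ with variance $1/n$. As $n\to\infty$, the variables $(2n\sigma_j)^2$ converge jointly in law to random points
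\[
0<\zeta_1<\zeta_2<\cdots,
\]
see \cite{Fo,RR}. We call $(\zeta_j)$ the Bessel process. For $\beta=2$ it is determinantal, with kernel
\[
K^{\rm Be}(x,y)=\frac{J_\alpha(\sqrt x)\sqrt y\,J_\alpha'(\sqrt y)-\sqrt x\,J_\alpha'(\sqrt x)J_\alpha(\sqrt y)}{2(x-y)} .
\]
Charlier and Doeraene \cite{CD}, extending \cite{TW}, expressed the joint law of any number of its points through a system of coupled Painlev\'e V equations. The bulk counterpart of the Bessel process is the sine process $\Sine$. It is the limit in law, as $\ell\to\infty$, of the eigenangles in $(-\pi,\pi]$ of the $\ell\times\ell$ circular orthogonal ($\beta=1$) or unitary ($\beta=2$) ensemble, multiplied by $\ell/2\pi$ \cite{Fo}.

Exact formulas for these processes matter because the processes are expected to be universal. The available proofs of universality rely on some structure in the model. They treat invariant ensembles with a one-particle potential \cite{Va,BEY,RW}, matrices with independent or weakly correlated entries \cite{TV,CL,EY,EKS}, and matrices with an independent Gaussian component \cite{Jo,LSY}. For several interacting matrices, Figalli and Guionnet \cite{FG} proved universality at small coupling, and some solvable two-matrix models were analysed in \cite{DK,DGZ}. To our knowledge, no general result was available at finite coupling. The aim of this paper is to prove universality from the regularity of the density alone.

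\subsection*{Semiconvex ensembles}

Let $\mathcal V_n$ be either the space $\F^{n\times(n+\alpha)}$ or the space of Hermitian $n\times n$ matrices over $\F$. We give it the scalar product $\langle X,X'\rangle=\Re\tr X^*X'$, with norm $|X|$. The operator norm is $\|X\|$.

\begin{definition}
A sequence of random matrices $X_n\in\mathcal V_n$ is \emph{semiconvex} if there are auxiliary random variables $Y_n$, possibly constant, with the following property. Given $Y_n$, the matrix $X_n$ has a positive $C^2$ density $p$ such that
\begin{equation}\label{hyp}
\nabla^2\log p(X)\ \ge\ -n\,w(X,Y_n)\,\mathrm{Id},\qquad\text{where } w\ge0 \text{ and } \sup_n\E\, w(X_n,Y_n)^4<\infty .
\end{equation}
\end{definition}

For the Gaussian ensembles, \eqref{hyp} is an equality with constant $w$. If $p=e^{-nV}$, the condition is an upper bound on the Hessian of $V$, and no lower bound is required.

\subsection*{Universality at the hard edge}

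Let $\sigma_1\le\dots\le\sigma_n$ be the singular values of $A_n\in\F^{n\times(n+\alpha)}$. Their symmetrized density at the origin, measured on the scale $\eta$, is
\[
\rho_n(\eta)=\frac1{\pi n}\sum_{j=1}^n\frac{\eta}{\sigma_j^2+\eta^2}.
\]
Convergence of sequences indexed by $j$ is meant in the sense of finite-dimensional distributions.

\begin{theorem}\label{hard}
Let $A_n\in\F^{n\times(n+\alpha)}$ be semiconvex, with $\sup_n\E(|A_n|^2/n)^2<\infty$.
\begin{itemize}
\item[1.] Every subsequence has a further subsequence along which
\[
\big((2n\sigma_j)^2\big)_{j\ge1}\ \longrightarrow\ (\vartheta\zeta_j)_{j\ge1},
\]
where $\vartheta\in(0,\infty]$ is a random variable independent of the Bessel process $(\zeta_j)$.
\item[2.] If $n\sigma_1$ is tight, there are $\eta_n\to0$ with $n\eta_n\to\infty$ such that
\[
\big((2\pi n\rho_n(\eta_n)\sigma_j)^2\big)_{j\ge1}\ \longrightarrow\ (\zeta_j)_{j\ge1}.
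\]
\item[3.] Suppose that the empirical law of the $\sigma_j$ converges weakly in probability to a deterministic law $\mu$. Suppose also that, whenever $\sigma$ is a singular value of $A$ with left and right unit singular vectors $u$ and $v$,
\begin{equation}\label{lip}
\Re\, u^*\nabla\log p(A)\,v\le n\,w\,\sigma .
\end{equation}
Then $\rho(0)=\lim_{\eta\to0}\frac1\pi\int\frac{\eta}{\sigma^2+\eta^2}d\mu(\sigma)$ exists, and $\vartheta=(\pi\rho(0))^{-2}$. In particular, if $\rho(0)>0$, then $((2\pi n\rho(0)\sigma_j)^2)_{j\ge1}\to(\zeta_j)_{j\ge1}$.
\end{itemize}
\end{theorem}

\begin{remark}
The alternatives in part 1 do occur. A Gaussian matrix shifted by $3I$ has no small singular values, so $\vartheta=\infty$. A Gaussian matrix with a random variance has a random $\vartheta$. The theorem excludes any other limit on the scale $1/n$. Without \eqref{lip}, we identify the dilation with a mesoscopic density only, and not with the macroscopic one.
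\end{remark}

\begin{corollary}\label{cor}
Let $\beta=2$ and let $A_n$ be as in part 2 of Theorem \ref{hard}. Let $x>0$, $0=r_0<r_1<\dots<r_k$ and $s_1,\dots,s_k\in[0,1]$, with $s_j\ne s_{j+1}$ and $s_{k+1}=1$. Let $N_j$ count the points $(2\pi n\rho_n(\eta_n)\sigma_i)^2$ in $(r_{j-1}x,r_jx)$. Then
\[
\lim_{n\to\infty}\E\prod_{j=1}^ks_j^{N_j}=\prod_{j=1}^k\exp\Big(-\frac{r_j}4\int_0^x\log\Big(\frac x\xi\Big)q_j(\xi)^2\,d\xi\Big),
\]
where $q_1,\dots,q_k$ is the solution of the coupled Painlev\'e V system constructed in \cite{CD}, with $q_j(\xi)\sim\sqrt{s_{j+1}-s_j}\,J_\alpha(\sqrt{r_j\xi})$ as $\xi\to0$.
\end{corollary}

\begin{proof}
The $N_j$ converge jointly in law to the occupancy numbers of the Bessel process. The generating function of the latter is the right-hand side, by \cite[Theorem 1.1]{CD}.
\end{proof}

\subsection*{Universality in the bulk}

Let $H_n$ be Hermitian, with eigenvalues $\lambda_j$ and empirical law $\mu_n$. Put
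\[
\rho_n(E,\eta)=\frac1{\pi n}\sum_{j=1}^n\frac{\eta}{(\lambda_j-E)^2+\eta^2}.
\]
Point configurations carry the vague topology.

\begin{theorem}\label{bulk}
Let $H_n$ be a semiconvex sequence of real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrices.
\begin{itemize}
\item[1.] There are $\eta_n\in[n^{-3/4},n^{-1/2}]$ such that, with $\rho_n(E)=\rho_n(E,\eta_n)$,
\[
\lim_{n\to\infty}\E\int_I\Big[\mathcal O\Big(\sum_j\delta_{n\rho_n(E)(\lambda_j-E)}\Big)-\E\,\mathcal O(\Sine)\Big]\rho_n(E)\,dE=0
\]
for every bounded interval $I$ and every bounded continuous function $\mathcal O$ of a configuration.
\item[2.] Suppose that $\mu_n$ converges weakly in probability to a deterministic law $\mu$. Then $\mu$ has a density $\rho\in L^3(\R)$. If $E$ is independent of $H_n$ and has any fixed law absolutely continuous with respect to $\mu$, then
\[
\sum_j\delta_{n\rho(E)(\lambda_j-E)}\ \longrightarrow\ \Sine\qquad\text{in law.}
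\]
\end{itemize}
\end{theorem}

\begin{remark}
No local law, rigidity estimate or regularity of $\mu$ is assumed. The conclusion is averaged over the energy, and we do not prove it at a fixed energy. Matrices with discrete entries are outside the scope of both theorems.
\end{remark}

\subsection*{Method}

We compress the resolvent, at a real energy, onto $\ell$ random directions. Integration by parts shows that, as $n\to\infty$ with $\ell$ fixed, the compression has an exactly solvable law, up to one scalar degree of freedom. This law is an inverse Wishart law at the hard edge, and the Cayley transform of a circular ensemble in the bulk. The local statistics are recovered by letting $\ell\to\infty$.

Reading the smallest singular values from a few rows of the inverse is an idea of Tao and Vu \cite{TV}, who identify the compression by a central limit theorem. Infinite Cauchy and inverse Wishart matrices were related to the sine and Bessel processes in \cite{BO,As}, and the scalar Cauchy law of the resolvent was studied in \cite{AW}. Another route from integration by parts to universality, through loop equations, is due to Bourgade and Huang \cite{BH}. What is new here is the use of \eqref{hyp}. At the hard edge, it makes the force on the singular values monotone, and a sum rule then shows that the force vanishes near the origin. In the bulk, it controls the divergence of a well-chosen vector field by a total derivative in the scale.

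\subsection*{Outline}

Section \ref{sec:ex} contains examples. Section \ref{sec:lem} contains two lemmas common to both proofs. Theorem \ref{hard} is proved in Section \ref{sec:hard}, and Theorem \ref{bulk} in Section \ref{sec:bulk}. Throughout, $C$ denotes constants independent of $n$, and $t^\pm=\max(\pm t,0)$.

\section{Examples and applications}\label{sec:ex}

\subsection{Multi-matrix models}

Let $X^{(1)},\dots,X^{(m)}$ have joint density proportional to $\exp(-n\Re\tr V)$. Here $V$ is a fixed polynomial of degree $d$ in these matrices, their adjoints, and deterministic matrices of bounded norm. Take $Y_n=(X^{(2)},\dots,X^{(m)})$. The second derivative of $\tr V$ with respect to $X^{(1)}$, in a direction $\Delta$, is a finite sum of traces in which $\Delta$ or $\Delta^*$ occurs twice. It is therefore at most $C(1+\max_i\|X^{(i)}\|)^d|\Delta|^2$. Thus $X^{(1)}$ is semiconvex whenever
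\begin{equation}\label{norms}
\sup_n\max_i\E\|X^{(i)}\|^{4d}<\infty .
\end{equation}
The same then holds for $X^{(1)}+Q(Y_n)$, for any function $Q$ with values in $\mathcal V_n$.

No smallness of the coefficients is needed. Condition \eqref{norms} holds when $\Re\tr V$ is even and uniformly convex, by comparison with a Gaussian \cite{Ha}. Operator norms in non-convex models are studied in \cite{GM}. For Hermitian matrices, one can also take $V=\sum_i(X^{(i)})^2+gP$, where $P$ is any polynomial in resolvents $(X^{(i)}-z)^{-1}$ with $z\notin\R$. Then $w$ is constant, and Theorem \ref{bulk} applies for every $g\in\R$.

\subsection{Chiral models}

Condition \eqref{lip} holds for $A=X^{(1)}$ in two families of models satisfying \eqref{norms}.

In the first, $A$ enters $V$ only through $AA^*$ and $A^*A$, and no convexity is assumed. Then $\nabla\log p=n(P_1A+AP_2)$ with polynomials $P_1,P_2$. This gives \eqref{lip}, after adding $\|P_1\|+\|P_2\|$ to $w$.

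In the second, all matrices are rectangular, and $\Re\tr V$ is uniformly convex and invariant under $X^{(i)}\mapsto UX^{(i)}U'$ for unitary $U,U'$. We integrate out the other matrices. The marginal law of $A$ is invariant and uniformly log-concave \cite{BL}. It is semiconvex with constant $Y_n$, by the computation for mixtures in Section \ref{sec:inv}. The function $t\mapsto\log p(A+(t-\sigma)uv^*)$ is even and concave, so the left side of \eqref{lip} is nonpositive. Moreover $\rho(0)>0$, by the next proposition.

\begin{proposition}
Let $A_n$ be as in Theorem \ref{hard}. Suppose that its unconditional density satisfies $\nabla^2\log p\le-cn\,\mathrm{Id}$ with $c>0$, and is unchanged when any one row is multiplied by $-1$. Then $n\sigma_1$ is tight.
\end{proposition}

\begin{proof}
Given the other rows, row $i$ is centred with covariance at most $C/n$, by the Brascamp--Lieb inequality \cite{BL}. Its distance $d_i$ to their span therefore satisfies $\E d_i^2\le C/n$. We have
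\[
\sum_j(n\sigma_j)^{-2}=n^{-2}\sum_id_i^{-2}\ge\Big(\sum_id_i^2\Big)^{-1}.
\]
Together with \eqref{tail} below, this gives $\P(n\sigma_1>L)\le CL^{-1/2}$.
\end{proof}

\subsection{Wilson loops}

Consider $U(n)$ lattice gauge theory in a finite box of $\mathbb Z^d$, with weight $\exp(ng\sum_P\Re\tr U_P)$, where $P$ runs over the plaquettes. Let $U$ be the holonomy of a simple loop. Given all link variables except one on the loop, $U$ has density proportional to $\exp(n\Re\tr\Theta U)$ with respect to Haar measure, where $\|\Theta\|\le2(d-1)|g|$. Write $U=(H-i)(H+i)^{-1}$. Then $H$ has conditional density proportional to
\[
\det(1+H^2)^{-n}\exp\big(n\Re\tr\Theta(H-i)(H+i)^{-1}\big),
\]
which satisfies \eqref{hyp} with constant $w$. By Theorem \ref{bulk}, the eigenvalues of a Wilson loop have $\mathrm{Sine}_2$ statistics in the energy-averaged sense, at every coupling and for any sequence of boxes and loops.

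\subsection{Ratio of the two smallest singular values}

If $n\sigma_1$ is tight, the dilation cancels in ratios, and $\sigma_2^2/\sigma_1^2\to\zeta_2/\zeta_1$ in law. For $\beta=2$, the formulas for this ratio in \cite{ACZ} and \cite[Section 2.4]{CD} therefore hold for all these ensembles, with no rescaling.

\section{Two general lemmas}\label{sec:lem}

Expectations include $Y_n$, and derivatives are taken with $Y_n$ fixed. For a vector field $\xi$ on $\mathcal V_n$, we write $\nabla\xi$ for its Jacobian, $\partial_\xi$ for the derivative along it, and
\[
\delta\xi=\dv\xi+\langle\xi,\nabla\log p\rangle .
\]
The trace of an operator on $\mathcal V_n$ is denoted $\Tr$. A function or a field is \emph{tame} if it is smooth and bounded, with bounded first derivatives. The first lemma is a standard Bochner-type inequality.

\begin{lemma}\label{bochner}
Assume \eqref{hyp}. For tame $\xi$ and $\varphi$,
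\[
\E\,\partial_\xi\varphi=-\E[\varphi\,\delta\xi],\qquad \E(\delta\xi)^2\le\E\big[\Tr(\nabla\xi\circ\nabla\xi)+nw|\xi|^2\big].
\]
Moreover $\E|\nabla\log p|^2\le Cn^3$.
\end{lemma}

\begin{proof}
For compactly supported $\xi$, the first formula is integration by parts, valid for any $C^1$ function $\varphi$. Apply it with $\varphi=\delta\xi$, and then to the field $\partial_\xi\xi$ with $\varphi=1$. Since $\dv\partial_\xi\xi=\partial_\xi\dv\xi+\Tr(\nabla\xi\circ\nabla\xi)$, we get
\begin{align*}
\E(\delta\xi)^2&=-\E\big[\partial_\xi\dv\xi+\langle\partial_\xi\xi,\nabla\log p\rangle+\nabla^2\log p\,(\xi,\xi)\big]\\
&=\E\big[\Tr(\nabla\xi\circ\nabla\xi)-\nabla^2\log p\,(\xi,\xi)\big].
\end{align*}
For tame $\xi$, multiply by a cutoff $\chi(X/t)$ and let $t\to\infty$. Fatou's lemma gives the inequality, and dominated convergence then gives the first formula. For the last claim, sum the inequality over an orthonormal basis of constant fields.
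\end{proof}

A standard Gaussian vector $g\in\F^\ell$ is normalized by $\E gg^*=I$.

\begin{lemma}\label{sample}
Let $r$ and $t_j$ be real numbers with $\sum t_j^2<\infty$. Let $g_j$ be independent standard Gaussian vectors in $\F^\ell$, and put
\[
T_\ell=rI+\sum_jt_j(g_jg_j^*-I).
\]
As $\ell\to\infty$, the $k$-th largest eigenvalue of $T_\ell/\ell$ converges in probability to the $k$-th largest positive $t_j$, or to $0$ if there is none. The same holds for $-T_\ell$ and $-t_j$.
\end{lemma}

\begin{proof}
We have $\E|\ell^{-1}\sum_{j>J}t_j(g_jg_j^*-I)|^2\le2\sum_{j>J}t_j^2$. For fixed $J$, the vectors $g_j/\sqrt\ell$, $j\le J$, are asymptotically orthonormal, and the scalar terms divided by $\ell$ tend to zero. Conclude by Weyl's inequality, letting $\ell\to\infty$ and then $J\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{hard}}\label{sec:hard}

\subsection{Monotonicity of the force}\label{sec:inv}

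Multiply $A=A_n$ on the left and on the right by independent Haar unitary matrices over $\F$. This does not change the singular values, and replaces $p$ by $\iint p(UAU')\,dU\,dU'$. The Hessian of the logarithm of a mixture is a weighted mean of the Hessians of the logarithms, plus the covariance of their gradients. So \eqref{hyp} still holds, with $w$ replaced by its conditional expectation given $Y_n$ and the singular values. We keep the letters $p$ and $w$.

Write $A=\sum_j\sigma_ju_jv_j^*$. By invariance,
\[
\nabla\log p(A)=n\sum_j\kappa_ju_jv_j^*
\]
with real $\kappa_j$. The $\kappa_j$ and $w$ are functions of $Y_n$ and the singular values. The basis $(u_j)$ is Haar distributed and independent of them. The new $n\kappa_j$ is a conditional expectation of the left side of \eqref{lip}, so \eqref{lip}, if assumed, gives $\kappa_j\le w\sigma_j$. Put
\[
x_j=n\sigma_j,\qquad f_j=\kappa_j+w\sigma_j,\qquad\Lambda^2=\frac1n\sum_jf_j^2 .
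\]

\begin{lemma}\label{force}
We have $|f_1|\le f_2\le\dots\le f_n$ and $\E\Lambda^2\le C$. For every $R>0$,
\begin{equation}\label{f1}
\lim_{n\to\infty}\E\Big[\frac{f_1^-\,x_1}{x_1^2+R^2}\Big]=0 .
\end{equation}
\end{lemma}

\begin{proof}
Differentiate the relation $\nabla\log p(UAU')=U\nabla\log p(A)U'$ in $U$ and $U'$. This shows that, for $j\ne k$, the matrices $u_jv_k^*\pm u_kv_j^*$ are eigenvectors of $\nabla^2\log p$, with eigenvalues $n(\kappa_k\mp\kappa_j)/(\sigma_k\mp\sigma_j)$. By \eqref{hyp}, $f_k\mp f_j\ge0$ for $j<k$. Next,
\[
\Lambda^2\le2n^{-3}|\nabla\log p|^2+2w^2|A|^2/n,
\]
so $\E\Lambda^2\le C$ by Lemma \ref{bochner} and the moment assumptions.

If $\beta=2$ or $\alpha\ge1$, then $n\kappa_1/\sigma_1$ is also an eigenvalue, with eigenvector $iu_1v_1^*$, or $u_1v^*$ where $Av=0$. In these cases $f_1\ge0$.

Let $\beta=1$ and $\alpha=0$. Fix $Y_n,\sigma_2,\dots,\sigma_n$, and regard $p,\kappa_1,w$ as functions of $t=\sigma_1$. Since $p$ is even in $t$, we have $\kappa_1(0)=0$. Also $\kappa_1'\ge-w$. The conditional density $q(t)$ of $\sigma_1$ on $(0,\sigma_2)$ is proportional to $p\prod_{k\ge2}(\sigma_k^2-t^2)$. Suppose that $\kappa_1(t)<0$, and let $t_0$ be the last zero of $\kappa_1$ before $t$. Then $q$ decreases on $[t_0,t]$, so
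\[
\kappa_1(t)^-q(t)\le\int_{t_0}^tw(t')q(t')\,dt'\le\int_0^{\sigma_2}w(t')q(t')\,dt' .
\]
Integration over $t\le L/n$ gives $\E[f_1^-;x_1\le L]\le CL/n$. Since $|f_1|\le\Lambda$, the expectation in \eqref{f1} is at most $CL/(nR)+C/L$ for every $L$.
\end{proof}

\subsection{A sum rule}

Put $\gamma=\frac\beta2(\alpha+1)-1\ge-\frac12$ and
\[
a_j(R)=\frac{R^2}{x_j^2+R^2},\qquad\cN(R)=\sum_ja_j(R).
\]
The tame field $\xi_R(A)=\frac12(n^2AA^*+R^2)^{-1}A$ fixes the singular vectors and moves $y_j=x_j^2$ at speed $c_j=1-a_j(R)$. Lebesgue measure induces the weight $\prod_{j<k}|y_j-y_k|^\beta\prod_jy_j^\gamma$ on the $y_j$. Hence
\[
\dv\xi_R=\sum_j\Big(\frac{dc_j}{dy_j}+\gamma\frac{c_j}{y_j}\Big)+\beta\sum_{j<k}\frac{c_j-c_k}{y_j-y_k}=\frac{\Gamma(R)}{R^2},
\]
where
\begin{equation}\label{Gamma}
\Gamma(R)=\frac\beta2\cN(R)^2+\Big(1-\frac\beta2\Big)\sum_ja_j(R)^2+\gamma\cN(R)\ \ge\ \frac{\cN(R)^2-\cN(R)}2\ \ge\ -\frac18 .
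\end{equation}
By Lemma \ref{bochner}, for every tame $h$,
\begin{equation}\label{loop}
\E\Big[h\frac{\Gamma(R)}{R^2}+\partial_{\xi_R}h+\frac h2\sum_j\Big(\frac{f_j}{x_j}-\frac wn\Big)(1-a_j(R))\Big]=0 .
\end{equation}
Take $h=1$. The terms containing $f_j$, $j\ge2$, are nonnegative, and the term containing $f_1$ is at least $-\Lambda/R$. Therefore $\E\Gamma(R)\le C(R+R^2)$ for all $R>0$, and
\begin{equation}\label{sumrule}
\E\,\cN(R)^2\le CR^2\quad(R\ge1),\qquad\E\sum_{j\ge2}\frac{f_jx_j}{1+x_j^2}\le C .
\end{equation}
In particular, for $L\ge1$,
\begin{equation}\label{tail}
\E\,\#\{j:x_j\le L\}\le CL,\qquad\E\sum_{x_j>L}x_j^{-2}\le\frac CL .
\end{equation}

We will also use the difference of \eqref{loop} at two scales $R<R'$:
\begin{equation}\label{loop2}
\E\Big[h\Big(\frac{\Gamma(R)}{R^2}-\frac{\Gamma(R')}{R'^2}\Big)+\partial h+\frac h2\sum_j\Big(\frac{f_j}{x_j}-\frac wn\Big)\big(a_j(R')-a_j(R)\big)\Big]=0 .
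\end{equation}
Here $\partial$ is the derivative along $\xi_R-\xi_{R'}$. This field moves $x_j^2$ at speed $a_j(R')-a_j(R)$, which lies in $[0,1-a_j(R)]$.

\subsection{The force vanishes at the hard edge}

We have $|f_j|\le2\Lambda$ for $j\le n/2$. So, along a subsequence, $(x_j,f_j)_{j\ge1}$ converges in law in $([0,\infty]\times\R)^{\mathbb N}$. We use the same letters for the limit. By \eqref{tail}, $\cN(R)$ and $\Gamma(R)$ converge jointly with this sequence, to the same expressions evaluated at the limit. Also $x_j\to\infty$ as $j\to\infty$.

\begin{lemma}\label{dichotomy}
Almost surely in the limit, $x_1>0$, and either $x_1=\infty$, or all the $x_j$ are finite and all the $f_j$ vanish.
\end{lemma}

\begin{proof}
If $k$ of the $x_j$ are zero, then $\Gamma(R)\to\beta k(k+\alpha)/2$ as $R\to0$. Since $\Gamma\ge-1/8$ and $\E\Gamma(R)\le C(R+R^2)$, Fatou's lemma gives $x_1>0$. If $k\le\infty$ of the $x_j$ are finite, then
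\begin{equation}\label{Rinf}
\Gamma(R)\to\beta k(k+\alpha)/2\quad\text{as }R\to\infty .
\end{equation}
In particular $\E\Gamma(R)^-\to0$ as $R\to\infty$.

Let $\mathcal E$ be the event $\sum_j1/x_j<\infty$. Outside $\mathcal E$, all the $x_j$ are finite and $\sum_jx_j/(1+x_j^2)=\infty$. By \eqref{sumrule} and Fatou's lemma, $\sum_{j\ge2}f_jx_j/(1+x_j^2)<\infty$. Since $|f_1|\le f_2\le\cdots$, all the $f_j$ vanish outside $\mathcal E$.

It remains to show that $x_1=\infty$ on $\mathcal E$. In \eqref{loop2}, take $h=\chi(\cN(R')/(\varepsilon R'))$. Here $\chi$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The field increases every $x_j$, so it decreases $\cN(R')$, and $\partial h\ge0$. The terms containing $f_j$, $j\ge2$, are nonnegative. The term containing $f_1$ has expectation at least $-o(1)$ by \eqref{f1}. The terms containing $w$ have total expectation $O(R'/n)$ by \eqref{sumrule}. On the support of $h$, $\Gamma(R')/R'^2\le4\varepsilon^2+C\varepsilon/R'$. Thus, in the limit $n\to\infty$,
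\[
\E[h\,\Gamma(R)^+]\le\E\Gamma(R)^-+R^2(4\varepsilon^2+C\varepsilon/R').
\]
On $\mathcal E$ we have $\cN(R')/R'=\sum_jR'/(x_j^2+R'^2)\to0$ as $R'\to\infty$, by dominated convergence. Letting $R'\to\infty$ and then $\varepsilon\to0$, we obtain $\E[\Gamma(R)^+;\mathcal E]\le\E\Gamma(R)^-$. Now let $R\to\infty$. By \eqref{Rinf}, $k=0$ on $\mathcal E$.
\end{proof}

\subsection{The Wishart law}

Fix $\ell\ge2$. Let $g_j\in\F^\ell$ consist of the first $\ell$ entries of $\sqrt n\,u_j$. The upper left $\ell\times\ell$ block of $(nAA^*)^{-1}$ is
\[
T=\sum_j\frac{g_jg_j^*}{x_j^2}.
\]
Its inverse $M$ is the Schur complement of the lower right block in $nAA^*$. By \eqref{tail} and Lemma \ref{dichotomy}, $T$ converges, jointly with $(x_j,f_j)$, to the same series with independent standard Gaussian vectors $g_j$. The limit is zero if $x_1=\infty$, and is positive definite otherwise.

\begin{lemma}\label{wishart}
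In the limit, conditionally on $x_1<\infty$, the matrix $M/\tr M$ is independent of $\tr M$. It has the law of $M_0/\tr M_0$, where $M_0=GG^*$ and $G$ is an $\ell\times(\ell+\alpha)$ standard Gaussian matrix.
\end{lemma}

\begin{proof}
The density of $AA^*$ is proportional to $\det(AA^*)^\gamma p(A)$. Take as coordinates $M$ and the entries of $AA^*$ outside the upper left block. The Jacobian is constant, and $\det AA^*$ equals $\det M$ times a function of the other coordinates.

Let $B$ be a traceless Hermitian $\ell\times\ell$ matrix. Moving $M$ in the direction $B$ moves $\sigma_j$ at speed $g_j^*Bg_j/(2nx_j)$. Note that $\kappa_j/x_j=f_j/x_j-w/n$ and $\sum_jg_j^*Bg_j=n\tr B=0$. So, for smooth $\varphi$ with compact support in the cone of positive definite matrices, integration by parts in $M$ gives
\begin{equation}\label{stein}
\E\big[\partial_B\varphi(M)+\gamma\,\varphi(M)\tr(M^{-1}B)\big]=-\frac12\E\Big[\varphi(M)\sum_j\frac{f_j}{x_j}\,g_j^*Bg_j\Big].
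\end{equation}
We show that the right side tends to zero, by splitting the sum at $x_j=L\ge1$. Since $f_j^2$ increases and $a_j(L)$ decreases with $j$, Chebyshev's sum inequality gives
\begin{equation}\label{cheb}
\sum_jf_j^2a_j(L)\le\Lambda^2\cN(L).
\end{equation}

For a Haar basis and traceless $B$, we have $\E(\sum_jt_jg_j^*Bg_j)^2\le C\sum_jt_j^2$ for deterministic $t_j$. So the terms with $x_j>L$ contribute at most
\[
C\,\E\Big(\sum_{x_j>L}\frac{f_j^2}{x_j^2}\Big)^{1/2}\le\frac CL\,\E\big[\Lambda\,\cN(L)^{1/2}\big]\le CL^{-1/2}.
\]
On the support of $\varphi$, $\sum_j|g_j|^2/x_j^2=\tr T$ is bounded. So the terms with $x_j\le L$ contribute at most
\[
CL\,\E\Big[|\varphi(M)|\max_{x_j\le L}|f_j|\Big].
\]
The variable inside tends to zero in probability. Indeed, the number of $x_j\le L$ is tight, and in the limit either $T=0$ or all the $f_j$ vanish. It is also bounded in $L^{4/3}$, by \eqref{cheb}, \eqref{sumrule} and H\"older's inequality. Letting $n\to\infty$ and then $L\to\infty$ proves that the right side of \eqref{stein} tends to zero.

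Let $\nu$ be the limiting law of $M$ on $\{x_1<\infty\}$. We have shown that $(\det M)^{-\gamma}d\nu$ has zero distributional derivative in all traceless directions. The slices $\{\tr M=t\}$ of the cone are convex. Hence the conditional density of $\nu$ on almost every slice is proportional to $(\det M)^\gamma$. The same is true for $M_0$, whose density is proportional to $(\det M)^\gamma e^{-\beta\tr M/2}$. Homogeneity of the determinant completes the proof.
\end{proof}

Condition on $x_1<\infty$, if this event has positive probability, and let $\ell\to\infty$. By Lemma \ref{sample} with $t_j=x_j^{-2}$ and $r=\sum t_j$, the $j$-th smallest eigenvalue of $\ell M$ tends to $x_j^2$ in probability. The smallest eigenvalues of $4\ell M_0$ tend in law to $(\zeta_j)$, and $\tr M_0/\ell^2\to1$. By Lemma \ref{wishart}, $M$ has the law of $\tau_\ell\,\ell^2M_0/\tr M_0$, where $\tau_\ell$ is independent of $M_0$. Since $x_1$ and $\zeta_1$ lie in $(0,\infty)$, the sequence $\tau_\ell$ is tight in $(0,\infty)$. If $\vartheta$ is a subsequential limit of it, then $(4x_j^2)$ has the law of $(\vartheta\zeta_j)$. On $\{x_1=\infty\}$ we put $\vartheta=\infty$. This proves part 1.

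\subsection{Identification of the dilation}

Note that $\cN(R)/R=\pi\rho_n(R/n)$. Take $h=\chi(\cN(R)/R)$, with $\chi$ smooth and compactly supported in $[0,\infty)$. In both \eqref{loop} and \eqref{loop2}, the derivative of $h$ is at most $C\cN(R)/R^3$ in absolute value.

First consider the Gaussian ensemble, for which $\kappa_j=-\beta\sigma_j$. In the limit $n\to\infty$, \eqref{loop} gives
\[
\E\big[h\cdot\big(\cN(R)^2/R^2-1\big)\big]=O(1/R).
\]
Since $\cN(R)/R$ is tight, it tends to $1$ in probability as $R\to\infty$. By scaling, the limit in part 1 satisfies
\begin{equation}\label{lln}
\cN(R)/R\to\vartheta^{-1/2}\qquad\text{in probability as }R\to\infty .
\end{equation}

If $n\sigma_1$ is tight, the possible laws of $\vartheta$ form a tight family in $[0,\infty)$. Then $\vartheta^{1/2}\cN(R)/R\to1$ uniformly over this family. So the law of $((2x_j\cN(R)/R)^2)_j$ converges to that of $(\zeta_j)$ when $n\to\infty$ and then $R\to\infty$. A diagonal choice of $R=n\eta_n$ proves part 2.

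For part 3, take $R'=n\eta$ in \eqref{loop2}, with fixed $\eta>0$. We have $\kappa_j\le w\sigma_j$, and $\kappa_j\ge-w\sigma_j-f_j^-$. So the sum in \eqref{loop2} is bounded in absolute value by
\[
\frac wn\cN(R')+\frac{f_1^-x_1}{x_1^2+R^2},
\]
whose expectation is at most $C\eta+o(1)$. Also $\cN(R')/R'$ converges in probability to $b(\eta)=\int\eta(\sigma^2+\eta^2)^{-1}d\mu(\sigma)$, and $b(\eta)\le C$ by \eqref{sumrule}. Let $n\to\infty$ and then $R\to\infty$. By \eqref{lln},
\[
\big|\E\big[\chi(\vartheta^{-1/2})\big(\vartheta^{-1}-b(\eta)^2\big)\big]\big|\le C_\chi\,\eta .
\]
As $\chi$ is arbitrary, $\vartheta^{-1/2}$ is almost surely equal to any limit point of $b(\eta)$ as $\eta\to0$. This proves part 3. \qed

\section{Proof of Theorem \ref{bulk}}\label{sec:bulk}

For $z=E+i\eta$ with $\eta>0$, write
\[
G_+=(H-z)^{-1},\quad G_-=G_+^*,\quad m(z)=\frac1n\tr G_+=a+ib,\quad K=n\eta .
\]
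Thus $b=\pi\rho_n(E,\eta)$ and $\int b\,dE=\pi$. We write $b_\eta$ for $b$ as a function of $E$, and $P_\eta$ for the Poisson kernel. Put
\[
\Phi(\eta)=\int b_\eta^3\,dE,\qquad\overline\Phi(\eta)=\E\Phi(\eta).
\]
Since $b_{\eta+\eta'}=P_{\eta'}*b_\eta$ and $|m'|\le b/\eta$, we have $-3\Phi/\eta\le\Phi'\le0$. Cauchy's theorem gives $\int m^2dE=\int m^3dE=0$. Together with the Cauchy--Schwarz inequality, this yields
\begin{equation}\label{hilb}
\int a^2\,dE=\int b^2\,dE\le(\pi\Phi)^{1/2},\qquad\int a^2b\,dE=\frac\Phi3 .
\end{equation}

\subsection{An a priori bound}

The next lemma is a finite $n$ comparison between the classical Fisher information and Voiculescu's free Fisher information \cite{Vo}.

\begin{lemma}\label{apriori}
We have $\overline\Phi(\eta)\le C$ for all $\eta\ge1/(2n)$.
\end{lemma}

\begin{proof}
Let $v(x)=\Re m(x+2i\eta)$. Consider the tame field $\xi=v(H)$, in which the function $v$ itself depends on $H$. Its divergence is
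\[
\dv\xi=\frac\beta2\sum_{j,k}\frac{v(\lambda_j)-v(\lambda_k)}{\lambda_j-\lambda_k}+\Big(1-\frac\beta2\Big)\sum_jv'(\lambda_j)+\frac1{4\eta^2}.
\]
The diagonal terms of the double sum are read as derivatives, and the last term comes from the dependence of $v$ on $H$. Inserting the definition of $v$, and using the Poisson formula and \eqref{hilb}, we find that the double sum equals
\[
n\sum_l\Re\big[m(\lambda_l+2i\eta)^2\big]=\frac{n^2}\pi\int(a^2-b^2)\,b\,dE=-\frac{2n^2}{3\pi}\Phi(\eta).
\]
In the same way,
\[
\sum_j|v'(\lambda_j)|\le\frac n{2\pi\eta}\int b^2\,dE,\qquad|\xi|^2\le\frac n\pi\int a^2b\,dE=\frac{n\Phi}{3\pi},
\]
where the second bound uses Jensen's inequality. By Lemma \ref{bochner}, $|\E\dv\xi|\le(Cn^3\,\E|\xi|^2)^{1/2}$. Hence $\overline\Phi\le C(1+K^{-1})\overline\Phi^{1/2}+CK^{-2}$. As $\overline\Phi$ is finite, the lemma follows.
\end{proof}

\subsection{A vector field with small divergence}

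Fix $\ell\ge2$ and a Hermitian $\ell\times\ell$ matrix $B$ over $\F$, with $\tr B=0$ and $|B|=1$. Let $W\in\F^{n\times\ell}$ have independent centred Gaussian entries of variance $1/n$, independent of $(H,Y_n)$. Define the tame field
\begin{equation}\label{field}
\xi_{E,\eta}=\frac{\eta^2}2(Z_++Z_-),\qquad Z_\pm=G_\pm SG_\mp,\qquad S=WBW^* .
\end{equation}
It is Hermitian, and it is real when $\beta=1$.

\begin{lemma}\label{key}
There are $\eta_n\in[n^{-3/4},n^{-1/2}]$, independent of $\ell$ and $B$, such that
\begin{equation}\label{small}
\lim_{n\to\infty}\int_\R\E(\delta\xi_{E,\eta_n})^2\,dE=0 .
\end{equation}
Moreover, $\overline\Phi(\eta_n)-\overline\Phi(\eta)\le C\eta+o(1)$ for each fixed $\eta>0$.
\end{lemma}

\begin{proof}
We compute the right side of the inequality in Lemma \ref{bochner}, starting with the average over $W$. If $P,Q$ are complex functions of $H$, Wick's formula and $\tr B=0$ give
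\begin{equation}\label{wick}
\begin{aligned}
\E_W\tr(SP)\tr(SQ)&=\frac2{\beta n^2}\tr PQ,\\
\E_W\tr(SPSQ)&=\frac1{n^2}\Big(\tr P\tr Q+\Big(\frac2\beta-1\Big)\tr PQ\Big).
\end{aligned}
\end{equation}
Put $t_{ij}=\eta^{i+j-1}n^{-1}\tr G_+^iG_-^j$. Then $t_{11}=b$, $t_{20}=\eta m'$, $t_{30}=\eta^2m''/2$, and $|t_{ij}|\le b$ for $i+j\ge2$. The resolvent identity gives $t_{ij}=(t_{i,j-1}-t_{i-1,j})/(2\sqrt{-1})$ for $i,j\ge1$. Hence
\begin{equation}\label{tt}
t_{22}=\frac{b-\Re t_{20}}2,\qquad t_{31}=\frac{t_{20}-b}4+\frac{t_{30}}{2\sqrt{-1}} .
\end{equation}
From \eqref{wick} we also get $\E_W|\xi|^2\le2\eta^2b^2$.

The Jacobian is $\nabla\xi[\Delta]=-\frac{\eta^2}2\sum_{\epsilon=\pm}(G_\epsilon\Delta Z_\epsilon+Z_\epsilon\Delta G_{-\epsilon})$. So $\nabla\xi\circ\nabla\xi$ is $\eta^4/4$ times the sum, over signs $\epsilon$ and $\tau$, of the four maps $\Delta\mapsto P\Delta Q$ with $(P,Q)$ equal to
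\begin{gather*}
(G_\epsilon G_\tau,\,Z_\tau Z_\epsilon),\qquad(Z_\epsilon Z_\tau,\,G_{-\tau}G_{-\epsilon}),\\
(G_\epsilon Z_\tau,\,G_{-\tau}Z_\epsilon),\qquad(Z_\epsilon G_\tau,\,Z_\tau G_{-\epsilon}).
\end{gather*}
Each map contributes $\frac\beta2\tr P\tr Q+(1-\frac\beta2)\tr PQ^T$ to the trace on $\mathcal V_n$. For $\beta=1$ we have $G_\epsilon^T=G_\epsilon$ and $Z_\epsilon^T=Z_{-\epsilon}$. After \eqref{wick}, every term is $\eta^4n^{-2}$ times a product of one, two or three traces, with six resolvents in total. We sort the terms by the number of traces.

\emph{Three traces.} These come from $\tr P\tr Q$ for the first two pairs. They involve the product $\tr(G_\epsilon G_\tau)\tr(G_{-\tau}G_\epsilon)\tr(G_{-\epsilon}G_\tau)$. Their total contribution is
\[
\frac\beta2K\big(b^2\Re t_{20}+b|t_{20}|^2\big).
\]

\emph{Two traces.} These occur only for $\beta=1$. Before the factor $1/4$, the term $\tr P\tr Q$ gives $(b+\Re t_{20})t_{22}$ for each of the first two pairs. The term $\tr PQ^T$ gives $\Re[(b+\overline{t_{20}})t_{31}]$ for each of the four pairs. By \eqref{tt} the multiples of $b^2$ cancel, and the total contribution is
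\[
\frac14\Big((\Im t_{20})^2+2\Im\big[(b+\overline{t_{20}})t_{30}\big]\Big)=O\big(b(|t_{20}|+|t_{30}|)\big).
\]

\emph{One trace.} These terms are $O(b/K)$.

We now integrate over $E$. We have $\Re m'=\partial_\eta b$. Since $b$ is harmonic, $(\partial_E^2+\partial_\eta^2)b^3=6b|m'|^2$. Therefore
\[
\int\big(b^2\Re t_{20}+b|t_{20}|^2\big)dE=\frac\eta3\Phi'+\frac{\eta^2}6\Phi''=\frac16(\eta^2\Phi')' .
\]
By \eqref{hilb} and Lemma \ref{apriori}, $\E[w\int b^2dE]\le C$ for $\eta\ge1/n$. So, for these $\eta$, Lemma \ref{bochner} gives
\begin{equation}\label{D}
0\le\int\E(\delta\xi_{E,\eta})^2dE\le\mathcal D(\eta):=\frac\beta{12}n\eta\,(\eta^2\overline\Phi')'+Ce(\eta)+\frac C{n\eta}+Cn\eta^2,
\end{equation}
where $e(\eta)^2=\E\int(|t_{20}|^2+|t_{30}|^2)dE\le C$. The function $\mathcal D$ does not depend on $\ell$ or $B$.

We have $m(E+i\eta)=i\int_0^\infty e^{ikE-k\eta}\widehat\mu_n(k)\,dk$. Plancherel's theorem therefore gives
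\[
\int_{1/n}^\infty e(\eta)^2\frac{d\eta}\eta\le C\,\E\int_0^\infty e^{-k/n}|\widehat\mu_n(k)|^2dk\le C\,\E\int b_{1/(2n)}^2\,dE\le C .
\]
The first term of $\mathcal D$ is a total derivative with respect to $d\eta/\eta$. Since $\overline\Phi'\le0$ and $|\overline\Phi'(1/n)|\le Cn$, we obtain
\[
\int_{1/n}^{n^{-1/2}}\mathcal D(\eta)\frac{d\eta}\eta\le\frac\beta{12n}|\overline\Phi'(1/n)|+C\sqrt{\log n}+C\le C\sqrt{\log n}.
\]
As $\mathcal D\ge0$, some $\eta_n\in[n^{-3/4},n^{-1/2}]$ has $\mathcal D(\eta_n)\le C(\log n)^{-1/2}$. This proves \eqref{small}.

The inequality $\mathcal D\ge0$ also gives $(\eta^2\overline\Phi')'\ge-C/(n\eta)-C\eta$ for $\eta\ge1/n$. Integrating from $1/n$, we find
\[
-\overline\Phi'(\eta)\le C\,\frac{1+\log(n\eta)}{n\eta^2}+C .
\]
A second integration, from $\eta_n$ to $\eta$, proves the last claim.
\end{proof}

\subsection{The circular ensemble}

From now on $\eta=\eta_n$, so $K\to\infty$. Let $E$ be a random variable with a fixed bounded density, independent of everything else. Put
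\[
x_j=n(\lambda_j-E),\qquad\Xi=\sum_j\delta_{x_j},\qquad r=m(E)-a .
\]
Here $m(E)=\sum_j1/x_j$, while $a$ and $b$ are still evaluated at $E+i\eta_n$.

The expected number of $x_j$ in an interval is at most $C$ times its length. The variables $a$ and $b$ are tight by \eqref{hilb} and Lemma \ref{apriori}. The variable $m(E)$ is tight by Boole's identity, which says that $\{E:|m(E)|>t\}$ has Lebesgue measure $2/t$. So, along a subsequence, $(\Xi,r,b)$ converges in law. We again keep the same letters for the limit.

Replacing $E$ by $E+t/n$ changes its law by $o(1)$ in total variation, and changes $b$ by a factor $1+O(t/K)$. Hence the limit $\Xi$ is stationary conditionally on $b$.

\begin{proposition}\label{sine}
In the limit, conditionally on $b$ and on $b>0$, the process $\sum_j\delta_{bx_j/\pi}$ is $\Sine$.
\end{proposition}

\begin{proof}
For $\varepsilon\in[0,\eta)$, put
\[
T^\varepsilon=W^*(H-E-i\varepsilon)^{-1}W,\qquad T_\pm=W^*G_\pm W,\qquad U^\varepsilon=(T^\varepsilon-m)(T^\varepsilon-\overline m)^{-1},
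\]
where $m=a+ib$. Since $\Im T^\varepsilon\ge0$, we have $\|U^\varepsilon\|\le1$ and $\|(T^\varepsilon-\overline m)^{-1}\|\le1/b$. The matrix $U=U^0$ is unitary, and it is symmetric when $\beta=1$.

For $\varepsilon>0$ and $\xi=\xi_{E,\eta}$, the resolvent identity gives
\[
\partial_\xi T^\varepsilon=-\frac{\eta^2}{2(\eta^2-\varepsilon^2)}\sum_\pm(T^\varepsilon-T_\pm)B(T^\varepsilon-T_\mp).
\]
Moreover, $\E_W|T_+-mI|^2\le Cb/K$. Also $\partial_\xi m=-\eta^2n^{-1}\tr(SG_+^3G_-)$, so \eqref{wick} gives $\E_W|\partial_\xi m|^2\le Cb/K^3$. Now use $U^\varepsilon=I-2ib(T^\varepsilon-\overline m)^{-1}$. When $b$ lies in a compact subset of $(0,\infty)$, we get
\begin{align*}
\partial_\xi U^\varepsilon={}&-\frac{\eta^2}{\eta^2-\varepsilon^2}\,ib\,(U^\varepsilon B+BU^\varepsilon)\\
&+O\big(|T_+-mI|+|T_+-mI|^2+|\partial_\xi m|\big),
\end{align*}
uniformly for $\varepsilon\le\eta/2$.

Let $h\in C_c^\infty(0,\infty)$, and let $\varphi$ be a polynomial in the entries of a matrix and their conjugates. For fixed $E$ and $W$, apply Lemma \ref{bochner} to the tame function $h(b)\varphi(U^\varepsilon)$. Average over $E$ and $W$, and let $\varepsilon\to0$. By \eqref{small},
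\begin{equation}\label{inv}
\lim_{n\to\infty}\E\Big[b\,h(b)\,\frac d{dt}\varphi(e^{itB}Ue^{itB})\Big|_{t=0}\Big]=0 .
\end{equation}

In the eigenbasis of $H$,
\[
T^0-aI=rI+\sum_j\frac{g_jg_j^*-I}{x_j},
\]
where the $g_j\in\F^\ell$ are independent standard Gaussian vectors, independent of $(H,E)$. We have $\E\sum_{|x_j|>L}x_j^{-2}\le C/L$ and $\P(\min_j|x_j|<1/L)\le C/L$. So this matrix converges, jointly with $(\Xi,r,b)$, to the matrix $T_\ell$ of Lemma \ref{sample} with $t_j=1/x_j$. On $\{b>0\}$, the limit of $U$ is $(T_\ell-ib)(T_\ell+ib)^{-1}$.

Polynomials remain polynomials under the maps $U\mapsto e^{itB}Ue^{itB}$. So \eqref{inv} shows that the conditional law of this limit, given $b>0$, is invariant under these maps for every traceless $B$. For $\beta=1$, they generate the action $U\mapsto VUV^T$ of $SU(\ell)$. For $\beta=2$, they generate the action $U\mapsto VUV'$ of $SU(\ell)\times SU(\ell)$. In both cases the action is transitive on each level set of the determinant, among symmetric unitary or unitary matrices respectively. Given $b$ and $\det U$, the law of $U$ is therefore the unique invariant law on that level set. Let $\theta$ be independent and uniform on $[0,1]$. It follows that, given $b$, the matrix $e^{2\pi i\theta/\ell}U$ is distributed as the circular ensemble.

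Let $\ell\to\infty$. An eigenvalue $c$ of $T_\ell$ gives the eigenangle $-2\arctan(b/c)$ of $U$. By Lemma \ref{sample}, the eigenangles of $U$, multiplied by $\ell/2\pi$, converge vaguely in probability to the points $-bx_j/\pi$. So, given $b$, the points $\theta-bx_j/\pi$ form a $\Sine$ process. Conditional stationarity removes the shift $\theta$, and $\Sine$ is invariant under reflection.
\end{proof}

\subsection{End of the proof}

Recall that $b=\pi\rho_n(E)$. For part 1, take $E$ uniform on $I$. The function
\[
(\Xi,b)\mapsto b\,\Big[\mathcal O\Big(\sum_j\delta_{bx_j/\pi}\Big)-\E\,\mathcal O(\Sine)\Big],
\]
extended by zero at $b=0$, is continuous. It is uniformly integrable by Lemma \ref{apriori}. By Proposition \ref{sine}, its expectation vanishes in every subsequential limit. This proves part 1.

For part 2, fix $\eta>0$ and put $P=P_{\eta-\eta_n}$, so that $b_\eta=P*b_{\eta_n}$. For $x,y\ge0$,
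\[
x^3-y^3-3y^2(x-y)=(x-y)^2(x+2y)\ge|x-y|^3 .
\]
Take $x=b_{\eta_n}(E')$ and $y=b_\eta(E)$, and integrate against $P(E-E')\,dE\,dE'$. The term linear in $x-y$ integrates to zero. Jensen's inequality in $E$ and Lemma \ref{key} give
\[
\E\int|b_{\eta_n}-b_{2\eta-\eta_n}|^3\,dE\le\overline\Phi(\eta_n)-\overline\Phi(\eta)\le C\eta+o(1).
\]
As $n\to\infty$, $b_{2\eta-\eta_n}$ converges to $\pi P_{2\eta}*\mu$, locally uniformly and in probability. By Lemma \ref{apriori} and Fatou's lemma, these limits are bounded in $L^3$, uniformly in $\eta$. Thus $\mu$ has a density $\rho\in L^3$. Letting $\eta\to0$, we conclude that $\rho_n\to\rho$ in $L^1_{\rm loc}$, in probability.

By approximation in total variation, we may assume that $E$ has a bounded density, with compact support, which vanishes where $\rho$ does. Then $\rho_n(E)/\rho(E)\to1$ in probability, and $b>0$ almost surely in every limit. Proposition \ref{sine} now gives part 2. \qed

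\end{document}
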